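\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{The von Neumann Algebra of Heavy Tailed Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rmk}[prop]{Remark}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\Q{\mathbf Q}
\def\Ma{{\mathcal M}}
\def\Na{{\mathcal N}}
\def\Da{{\mathcal D}}
\def\Ka{{\mathcal K}}
\def\Ea{{\mathcal E}}
\def\Ba{{\mathcal B}}
\def\Fa{{\mathcal F}}
\def\Ra{{\mathcal R}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\tr{\operatorname{tr}}
\def\tp{^{\mathsf T}}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}

\begin{document}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{{\it MSC 2020 subject classifications.} 60B20, 46L54, 60E07, 37A20.}
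\footnotetext{{\it Key words.} Random matrices, stable distributions, Cartan subalgebras, localization.}}

\begin{abstract}
Take $k\ge2$ independent $N\times N$ symmetric matrices with i.i.d.\ entries. When the variance is finite, Voiculescu's theorem says that their large $N$ limit generates the free group factor $L(\F_k)$. We determine the limiting algebra when the entries are in the domain of attraction of an $\alpha$-stable law, $0<\alpha<2$, the setting in which Ben Arous and Guionnet found the spectrum of one matrix. For every $\alpha$ and $k$ it is the wreath product factor $L(\Z\wr\F_\infty)$, which embeds in no free group factor. Its Cartan subalgebra is the limit of the diagonal matrices. It follows that the diagonal of a resolvent, and the truncation of the entries, are approximated by noncommutative polynomials in the resolvents which do not depend on $N$.
\end{abstract}

\section{Introduction}

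This article is about the joint limit of several large random matrices with heavy tailed entries. Fix $k\ge 2$ and let $(x^c_{ij},\ i\le j,\ 1\le c\le k)$ be i.i.d.\ real variables, with $x^c_{ji}=x^c_{ij}$.

If these variables are centered with variance one, the matrices $(N^{-1/2}x^c_{ij})_{i,j\le N}$ converge jointly to $k$ free semicircular elements \cite{voi91,dykema}. The von Neumann algebra that they generate is the free group factor $L(\F_k)$. This extension of Wigner's theorem is the basic link between random matrices and operator algebras.

Our hypothesis is instead that, for some $\alpha\in]0,2[$ and some slowly varying $L$,
\begin{equation}\label{tail}
\P(|x^c_{ij}|\ge u)=L(u)u^{-\alpha}.
\end{equation}
Nothing is assumed about the signs. With $a_N=\inf\{u:\P(|x^c_{ij}|\ge u)\le 1/N\}$, set
$$A^c_N=a_N^{-1}(x^c_{ij})_{i,j\le N},\qquad R_N^c=(i-A_N^c)^{-1},\qquad R_N=(R^1_N,\dots,R^k_N).$$
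These are the L\'evy matrices of Cizeau and Bouchaud \cite{CB}. The counterpart of Wigner's theorem for them is due to Ben Arous and Guionnet \cite{BAG}: the spectral measure of $A^c_N$ converges to a law $\mu_\alpha$. We prove the counterpart of Voiculescu's theorem. Recall that $\Z\wr\F_\infty=(\bigoplus_{\F_\infty}\Z)\rtimes\F_\infty$.

\begin{theo}\label{main}
Let $\alpha\in]0,2[$, $k\ge2$, and assume \eqref{tail}.
\begin{enumerate}
\item For every noncommutative $*$-polynomial $P$, $\frac1N\tr P(R_N)$ converges in probability to a constant $\tau_{\alpha,k}(P)$. Let $\Na$ be the von Neumann algebra generated by the variables in the GNS representation of $\tau_{\alpha,k}$.
\item $\Na$ is isomorphic to $L(\Z\wr\F_\infty)$. In particular it depends neither on $\alpha$ nor on $k$.
\item $\Na$ has a Cartan subalgebra, unique up to unitary conjugacy, and embeds in no free group factor. Every finite family of self-adjoint generators of $\Na$ has free entropy dimension $\delta_0\le1$.
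\end{enumerate}
\end{theo}

The first item is essentially known. Bordenave, Caputo and Chafa\"\i\ \cite{BCC} showed that a L\'evy matrix converges locally to an operator on the Poisson weighted infinite tree. Ryan \cite{ryan} and Male \cite{male} computed the joint moments of truncated matrices and found that they are not asymptotically free. They are instead traffic independent \cite{male} and free over the diagonal \cite{ACDGM}; see \cite{BGM} for the related large deviations. These descriptions supply the diagonal matrices as additional data. They place $\Na$ inside a larger algebra, and to our knowledge $\Na$ itself had not been identified for any $\alpha<2$. Wreath products occur in the matrix model of Imbert \cite{imbert}, which is designed to approximate a lamplighter group.

The reason for Theorem \ref{main} is that the additional data are already contained in the matrices. To say this at finite $N$, let $\Delta(W)$ be the diagonal part of $W$, and $\|W\|_2^2=\frac1N\tr W^*W$. A {\it $\Delta$-polynomial} is an expression built from the $R^c$ and their adjoints by finitely many linear combinations, products and applications of $\Delta$. A {\it cutoff} is an odd, bounded, almost everywhere continuous function $\chi:\R\to\R$ with $|\chi(x)|\le C|x|$. We write $\chi[A]$ for the matrix $(\chi(A_{ij}))$.

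\begin{theo}\label{main2}
Under the hypotheses of Theorem \ref{main}, let $W_N$ be either a fixed $\Delta$-polynomial evaluated at $R_N$, or $\chi[A^c_N]$ for a fixed cutoff $\chi$. For every $\delta>0$ there is an ordinary $*$-polynomial $P$ such that
$$\limsup_{N\to\infty}\E\|W_N-P(R_N)\|_2^2\le\delta .$$
\end{theo}

\begin{rmk}
Polynomials commute with changes of orthonormal basis. So if the matrices are only given as $U A_N^cU^*$, for an unknown unitary $U$, one can still approximate $UW_NU^*$. This applies to the two main tools of \cite{BAG}, the diagonal of the resolvent and the truncation $\chi(x)=x1_{|x|\le B}$. Our proof gives no bound on the degree of $P$, and it does not single out individual coordinate vectors at finite $N$.
\end{rmk}

Both theorems come from a statement about the limiting tree. In Section \ref{sectree} we recall the tree with $k$ colors, its weighted adjacency operators $X_1,\dots,X_k$, the algebra $\Ma$ of all bounded equivariant operators on it, and the subalgebra $\Da$ of the diagonal ones.

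\begin{theo}\label{main3}
Let $\alpha\in]0,2[$ and $k\ge2$.
\begin{enumerate}
\item The operators $X_1,\dots,X_k$ generate $\Ma$.
\item There is an isomorphism of $\Ma$ with $L(\Z\wr\F_\infty)$ which sends $\Da$ onto $L(\bigoplus_{\F_\infty}\Z)$.
\end{enumerate}
\end{theo}

The difficulty is to produce, from the $X_c$ alone, operators of rank one on the tree. Localized eigenvectors would provide them. For a single L\'evy matrix, however, localization is only available when $\alpha<1$ \cite{BG,ABL}, and for $\alpha>1$ the eigenvectors are delocalized at all nonzero energies \cite{ALY}. We therefore use the non-normal operator
$$Z=X_1+e^{i\pi/4}X_2 .$$
A resonance of $Z$ requires two real conditions. Weak edges are then harmless as soon as their weights are square summable, which is exactly the condition $\alpha<2$. A similar counting of complex resonances appears in the physics literature \cite{DTK}.

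In Section \ref{secgreen} we show that the Green function of $Z$ is square summable at large complex energies, using a transfer operator in the tradition of \cite{AAT,ABL}. In Section \ref{secres} an area formula shows that its singularities are accounted for by eigenvalues. This takes the place of the Simon--Wolff criterion \cite{SW}, which needs self-adjointness. In Section \ref{secrank} we obtain a measure with values in $\Na$ whose atoms have rank one. Sections \ref{secrigid} and \ref{secproof} use it to show that the pair $(X_1,X_2)$, known up to unitary equivalence, determines the vertices of the tree, and to conclude that $\Na=\Ma$. Section \ref{secoe} identifies $\Ma$, by an edge sliding argument modeled on those of Bowen \cite{bowen1,bowen2}. An estimate on stable densities is left to the Appendix.

\section{The limiting tree and truncation of the entries}\label{sectree}

Let $T$ be the following random tree with root $o$. For each color $c\le k$, every vertex has infinitely many children joined to it by edges of color $c$. The weights of these edges form a Poisson process of intensity $\alpha w^{-1-\alpha}dw$ on $]0,\infty[$, and all these processes are independent. Throughout,
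$$\beta=\alpha/2\in]0,1[.$$
The squared weights $r=w^2$ have intensity $\beta r^{-1-\beta}dr$ and are summable at each vertex. The subtree $T_v$ of descendants of $v$ has the law of $T$. A {\it $c$-cluster} is a connected component of the edges of color $c$. The kernel $X_c(x,y)$ is the weight of $xy$ if this is an edge of color $c$, and zero otherwise.

The tree is unimodular \cite{AS,AL}. This means that the mass transport principle
$$\E\sum_xf(T,o,x)=\E\sum_xf(T,x,o)$$
holds for Borel $f\ge0$. An object attached to $T$ is {\it equivariant} if it is defined without reference to the root. The equivariant operators $m=(m_T)$ on $\ell^2(T)$ with essentially bounded norm form a von Neumann algebra $\Ma$, with faithful normal trace $\tau(m)=\E\langle e_o,me_o\rangle$. Thus $\|m\|_2^2=\E\|me_o\|^2$.

The weights are distinct, so different vertices give different rooted trees. Hence $\Ma$ is the algebra of the measure preserving equivalence relation $\Ra$ obtained by changing the root, and $\Da$ is its Cartan subalgebra \cite{FM}. The relation $\Ra$ is ergodic. This is standard, and it also follows from Section \ref{secoe}, which is independent of Sections \ref{secgreen}--\ref{secproof}. By \cite{FM} there are symmetric equivariant sets $\Gamma_L$ of pairs of vertices, increasing to the set of all pairs, such that each vertex has at most $L$ partners in $\Gamma_L$.

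Closed densely defined equivariant operators are the operators affiliated with $\Ma$. Since $\Ma$ is finite, they form an algebra, injective ones are invertible in it, and none is a proper extension of another \cite{MvN}. So if $Z$ is an equivariant kernel with $Z(x,y)=Z(y,x)$ and square summable rows, the finitely supported vectors are a core for its maximal operator. Writing $\phi\tp\phi'=\sum_x\phi(x)\phi'(x)$, we get almost surely
\begin{equation}\label{sym}
\phi\tp Z\phi'=(Z\phi)\tp\phi'\qquad\text{whenever }\phi,\phi',Z\phi,Z\phi'\in\ell^2(T).
\end{equation}
In particular $X_c$ is self-adjoint. We put $R^c=(i-X_c)^{-1}$. On $\Ma$, the map $\Delta$ is the conditional expectation onto $\Da$.

\begin{prop}\label{conv}
For every $\Delta$-polynomial $W$ and every cutoff $\chi$,
$$\tfrac1N\tr W(R_N)\to\tau(W(R))\ \text{ in probability},\qquad
\E\|W(R_N)-\chi[A_N^c]\|_2^2\to\|W(R)-\chi[X_c]\|_2^2 .$$
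\end{prop}

\begin{proof}
Keep only the off-diagonal entries with modulus in $[\delta,1/\delta]$. Then erase the rows and columns of the indices which carry more than $L$ of them, all colors together.

By Karamata's theorem, the entries smaller than $\delta$ form a matrix with $\limsup_N\E\|\cdot\|_2^2\le C\delta^{2-\alpha}$. The other erased entries form a matrix whose expected rank, divided by $N$, vanishes when $N\to\infty$, then $L\to\infty$, then $\delta\to0$. By the resolvent identity, the change in $R_N^c$ vanishes in $\E\|\cdot\|_2^2$ in this limit. So does the change in $W(R_N)$, because $\Delta$ contracts both $\|\cdot\|_2$ and the operator norm. So does the change in $\chi[A_N^c]$, because $|\chi(x)|\le C\min(|x|,1)$ and the expected number of erased entries larger than $\delta$ in a row vanishes. The same estimates hold on $T$.

The truncated matrices have norm at most $L/\delta$, so their resolvents may be replaced by polynomials. The quantities in the statement then become averages of bounded, almost everywhere continuous, local functions of a weighted graph. Where this graph is locally a tree, the signs of the entries are removed by conjugating with a diagonal matrix of signs. This commutes with $\Delta$, and with $\chi[\cdot]$ since $\chi$ is odd. Finally, the graph with unsigned weights is a truncated marked Erd\H{o}s--R\'enyi graph, and it converges locally in probability to the truncation of $T$.
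\end{proof}

This proves the first item of Theorem \ref{main} and identifies $\Na$ with the subalgebra of $\Ma$ generated by $R^1,\dots,R^k$. We let $E_\Na$ be the trace preserving conditional expectation onto it. We also need the known fact that $\mu_\alpha$ has no atom (see \cite{BDG,BG}), whose proof is short.

\begin{lem}\label{noatom}
On the tree with one color, a given $x\in\R$ is almost surely not an eigenvalue of $X_1$.
\end{lem}

\begin{proof}
Let $b=-\Im\langle e_o,(x+i\eta-X_1)^{-1}e_o\rangle$ for $\eta>0$. Schur's formula gives $b\le(\sum_ur_ub_u)^{-1}$, where the $b_u$ are independent copies of $b$. The sum has the law of $(\E b^\beta)^{1/\beta}S$, with $S=\sum_ur_u$. Hence $(\E b^\beta)^2\le\E S^{-\beta}<\infty$. If the eigenprojection at $x$ had positive trace, $\E b^\beta$ would diverge as $\eta\to0$.
\end{proof}

\section{The Green function at large complex energy}\label{secgreen}

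We take $k=2$ until the end of Section \ref{secproof}. The operator $Z=X_1+e^{i\pi/4}X_2$ is affiliated with $\Na$. Let $Z_v$ be its restriction to $T_v$; it also satisfies \eqref{sym}. For a child $u$ of $v$ we have $Z(v,u)^2=\theta_ur_u$, where $\theta_u$ is $1$ or $i$ according to the color.

\begin{prop}\label{green}
There are $\rho_0,C<\infty$ such that the following holds for each $z$ with $|z|\ge\rho_0$. Almost surely, for every vertex $v$, $z-Z_v$ is injective and there is $\gamma_v\in\ell^2(T_v)$ with $(z-Z_v)\gamma_v=e_v$. Put $g_v=\gamma_v(v)$ and, with sums over the children of $v$,
\begin{equation}\label{rec}
\psi_v=e_v+\sum_uZ(v,u)\gamma_u,\qquad \e_v=z-\sum_u\theta_ur_ug_u .
\end{equation}
Then $\gamma_v=\psi_v/\e_v$, $g_v=1/\e_v$, and
\begin{equation}\label{mom}
\tfrac12\le|z|^\beta\,\E|g_v|^\beta\le2,\qquad \E\big[\|\psi_v\|^2|g_v|^{1+\beta}\big]\le C .
\end{equation}
\end{prop}

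\begin{proof}
Let $\rho=|z|$. Call the law of a complex variable $g$ {\it admissible} if $\frac12\le\rho^\beta\E|g|^\beta\le2$. Let $\Sigma=\sum_u\theta_ur_ug_u$ with i.i.d.\ admissible $g_u$, and let $p$ be its density. By Lemma \ref{stable}, the integral of $p$ along any line is at most $C\rho$, and
$$\P(|\Sigma|\ge\delta\rho)\le C\delta^{-\beta}\rho^{-2\beta},\qquad \sup_{|x|\ge\rho/2}p(x)\le C\rho^{-2\beta}.$$
Separating $|z-\Sigma|\le1$ from the rest, we find $\E[|z-\Sigma|^{-a};|\Sigma|\ge\rho/2]\le C_a\rho^{-2\beta}$ for $0<a<2$. Therefore, uniformly over admissible laws as $\rho\to\infty$,
\begin{equation}\label{neg}
\E|z-\Sigma|^{-\beta}\sim\rho^{-\beta},\qquad \E|z-\Sigma|^{-2\beta}\le C\rho^{-2\beta},\qquad\E|z-\Sigma|^{-1-\beta}\le C .
\end{equation}
In particular $g'=1/(z-\Sigma)$ is again admissible.

{\it The transfer operator.} Let $F\ge0$ be a bounded function on the unit circle, extended to $\C\setminus\{0\}$ by $F(y)=F(y/|y|)$. For $|\omega|=1$ define
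$$\Ka F(\omega)=\beta\sum_{\theta\in\{1,i\}}\int_0^\infty s^{-\beta}\,\E\big[|y|^{-1-\beta}F(1/y)\big]\,ds,\qquad y=z-\Sigma-\theta s\omega .$$
Suppose that the children carry i.i.d.\ pairs $(g_u,q_u)$ with $q_u\ge0$, and put $q'=\sum_ur_u|g_u|^2q_u$. Mecke's formula for Poisson processes and the substitution $s=r|g|$ give
\begin{equation}\label{mecke}
\E\big[q'|g'|^{1+\beta}F(g')\big]=\E\big[q|g|^{1+\beta}\,\Ka F(g)\big].
\end{equation}

Since $\int_\C|x|^{-1-\beta}|y_0-x|^{-1-\beta}dx=C|y_0|^{-2\beta}$, integration over $\omega$ and \eqref{neg} yield
$$\|\Ka F\|_1\le C\rho^{-2\beta}\|F\|_\infty .$$
To bound $\|\Ka F\|_\infty$, fix $K\ge1$ and take $\rho$ so large that $K/\rho\le\rho/4$. For $|y|\le\rho/4$, cutting the integral at $s=\rho/4$,
$$\int_0^\infty s^{-\beta}p(z-y-\theta s\omega)\,ds\le C\rho^{1-\beta}\rho^{-2\beta}+C\rho^{-\beta}\rho\le C\rho^{1-\beta}.$$
So the region $|y|\le K/\rho$ contributes at most $CK^{1-\beta}\|F\|_1$ to $\Ka F(\omega)$. For the other region, fix $y_0=z-\Sigma$ and cut the integral at $s=|y_0|/2$:
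$$\int_0^\infty s^{-\beta}|y_0-\theta s\omega|^{-1-\beta}1_{|y_0-\theta s\omega|>K/\rho}\,ds\le C|y_0|^{-2\beta}+C|y_0|^{-\beta}(K/\rho)^{-\beta}.$$
By \eqref{neg} we obtain
$$\|\Ka F\|_\infty\le CK^{1-\beta}\|F\|_1+C(K^{-\beta}+\rho^{-2\beta})\|F\|_\infty .$$
Choose $K$ large, and then $\rho_0$ large. For every admissible law, $\Ka$ then divides the norm $\|F\|_\infty+K\|F\|_1$ by at least $2$.

{\it The solution.} Cut the tree at depth $n$ and put $\gamma_v=e_v/z$ at that depth. Define $\psi_v$, $\e_v$ and $\gamma_v=\psi_v/\e_v$ recursively by \eqref{rec}, and mark the results at the root by $(n)$. All laws met on the way are admissible. The squared norm of the part of $\psi$ at depth $j$ is obtained from $q=1$ by $j$ steps $q\mapsto q'$. So \eqref{mecke} gives
\begin{equation}\label{depth}
\E\big[\|\psi^{(n)}\|^2|g^{(n)}|^{1+\beta}\big]\le C\sum_{j\ge0}2^{-j}.
\end{equation}

Thus the norms $\|\gamma^{(n)}\|$ are tight, and almost surely some subsequence is bounded. The rows of $Z$ are in $\ell^2$, so any weak limit $\gamma$ solves $(z-Z)\gamma=e_o$. The same holds in each $T_v$. If $(z-Z_v)\phi=0$, then $\phi(v)=\phi\tp(z-Z_v)\gamma_v=0$ by \eqref{sym}. The restriction of $\phi$ to the subtree of each child $u$ then lies in the kernel of $z-Z_u$, and by induction $\phi=0$.

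By uniqueness, the restriction of $\gamma_v$ to $T_u$ is $g_vZ(v,u)\gamma_u$. The equation at $v$ then reads $g_v\e_v=1$. Uniqueness also shows that $(g^{(n)}-g_o)1_{\|\gamma^{(n)}\|\le L}\to0$ almost surely for each $L$. Hence $g^{(n)}\to g_o$ in probability. The moments of order $1+\beta$ are bounded, so $g_o$ is admissible. The proof of \eqref{depth} now applies to $\psi_o$ itself.
\end{proof}

We drop the index $o$, and from now on $p$ is the density of $\Sigma=z-\e$.

\begin{lem}\label{nondeg}
For $|z|\ge\rho_0$, the density $p$ is everywhere positive, and $(g,\gamma\tp\gamma)$ has a density on $\C^2$.
\end{lem}

\begin{proof}
The support $V$ of $\Sigma$ is the closed convex cone generated by the supports of $g$ and $ig$. It contains a quadrant. Since $g=1/(z-\Sigma)$, letting $\Sigma$ go to infinity along a ray shows that $-1/x$ and $-i/x$ belong to $V$ for all nonzero $x\in V$. If $V$ were a sector of angle $a\le\pi$, it would thus contain a sector of angle $a+\pi/2$. So $V=\C$. By stability, $p$ is the convolution of two continuous densities with full support, and is therefore positive.

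Let $d=\gamma\tp\gamma$. H\"older's inequality and \eqref{mom} give $\E|d|^\beta<\infty$. The vector
$$(z-\e,\ \psi\tp\psi-1)=\sum_u\theta_ur_u(g_u,d_u)$$
is $\beta$-stable. The modulus of its Fourier transform is $\exp(-c_\beta\E[|\Re\xi^*(g,d)|^\beta+|\Im\xi^*(g,d)|^\beta])$. This is integrable in $\xi\in\C^2$ unless $d=\kappa g$ almost surely for a constant $\kappa$. In that case $\psi\tp\psi$ would equal both $1+\kappa(z-\e)$ and $\e^2d=\kappa\e$. This is impossible since $\e$ is not constant. So $(\e,\psi\tp\psi)$ has a density, and so has $(g,d)=(1/\e,\psi\tp\psi/\e^2)$.
\end{proof}

\section{From resonances to eigenvalues}\label{secres}

Fix an open disc $D\subset\{|z|>\rho_0\}$, and let $dz$ be area measure. Call $z\in D$ {\it regular} if $\gamma_v(z)$ exists for all $v\ne o$ and $\sum_ur_u\|\gamma_u(z)\|^2<\infty$, the sum being over the children of $o$. As above, $z-Z_v$ is then injective for all $v\ne o$. Almost surely, almost every $z$ is regular. By uniqueness, the regular set and the $\gamma_v(z)$ are Borel in $(T,z)$.

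For regular $z$, \eqref{rec} defines $\psi(z)$ and $\e(z)$, and $(z-Z)\psi(z)=\e(z)e_o$. By \eqref{sym}, $g_u(z')-g_u(z)=(z-z')\gamma_u(z)\tp\gamma_u(z')$. Hence
\begin{equation}\label{diff}
\e(z)-\e(z')=(z-z')\,\psi(z)\tp\psi(z').
\end{equation}

Let $\Lambda_o$ be the set of regular $\l$ such that $\e(\l)=0$, $\psi(\l)\tp\psi(\l)\ne0$, and $\psi(z)\to\psi(\l)$ along a set of Lebesgue density one at $\l$. By \eqref{diff} the corresponding vectors form a biorthogonal system with their conjugates, so $\Lambda_o$ is countable. Each $\l\in\Lambda_o$ is an eigenvalue of $Z$. Its eigenspace is $\C\psi(\l)$, because an eigenvector vanishing at $o$ restricts to the kernel of each $\l-Z_u$. Put
$$a_o(\l)=\frac{\|\psi(\l)\|^2}{|\psi(\l)\tp\psi(\l)|^2}.$$

\begin{prop}\label{kacrice}
We have $0<\E\sum_{\l\in\Lambda_o}a_o(\l)<\infty$. Let $F(T,z,\psi)$ be bounded, Borel, and continuous in $(z,\psi)$ on $D\times\{\psi\in\ell^2(T):\psi(o)=1\}$. Then
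$$\lim_{t\to\infty}\frac1{2\pi\log t}\,\E\int_D F(T,z,\psi(z))\frac{\|\psi(z)\|^2}{|\e(z)|^2}1_{|\e(z)|>1/t}\,dz=\E\sum_{\l\in\Lambda_o}a_o(\l)F(T,\l,\psi(\l)).$$
\end{prop}

\begin{proof}
Write the two sides as $\lim\E\nu_t(F)$ and $\E\nu(F)$.

{\it Step 1: the total mass.} We have $\|\psi\|^2=1+\sum_ur_u\|\gamma_u\|^2$. By Mecke's formula, the measure $\E[\|\psi(z)\|^2;\e(z)\in dy]$ has the density
\begin{equation}\label{H}
H(z,y)=p(z-y)+\sum_{\theta\in\{1,i\}}\E\Big[\|\gamma\|^2\int_0^\infty p(z-y-\theta rg)\,\beta r^{-\beta}dr\Big].
\end{equation}
After the substitution $s=r|g|$, the factor in front of the integral is $\|\psi\|^2|g|^{1+\beta}$. By \eqref{mom} and Lemma \ref{stable}, $H$ is thus bounded on $D\times\{|y|\le1\}$ and continuous in $y$. Moreover $\E[\|\psi\|^2|\e|^{-2};|\e|>1]\le C$ by \eqref{mom}. Therefore
$$\lim_{t\to\infty}\E\nu_t(1)=\int_DH(z,0)\,dz=:I .$$
This is finite, and positive by Lemma \ref{nondeg}.

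{\it Step 2: reduction to one inequality.} Let $\l\in\Lambda_o$. Along a set of density one at $\l$ we have $\psi(z)\to\psi(\l)$ and, by \eqref{diff}, $\e(z)\sim(z-\l)\psi(\l)\tp\psi(\l)$. Integrate over disjoint small discs around finitely many such points. This gives $\liminf\nu_t(F)\ge\nu(F)$ almost surely when $F\ge0$. Suppose that
\begin{equation}\label{lower}
\E\nu(1)\ge I .
\end{equation}
For $0\le F\le1$, Fatou's lemma applied to $F$ and to $1-F$ then gives $\E\nu_t(F)\to\E\nu(F)$. So it remains to prove \eqref{lower}.

{\it Step 3: the area formula.} Number the children of color $1$ of the root so that $r_1>r_2>\cdots$. Let $\Fa$ be generated by all the data, subtrees included, except ${\bf r}=(r_1,r_2)$. Let $f$ be the conditional density of ${\bf r}$ given $\Fa$. The regular set is $\Fa$-measurable, and on it
$$\e(z,{\bf r})=b(z)-L_z{\bf r},\qquad L_z{\bf r}=r_1g_1(z)+r_2g_2(z),$$
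with $b$ and $L_z$ also $\Fa$-measurable. Since $g$ has a density, $L_z:\R^2\to\C$ is invertible for almost every $z$. Put $U(z)=L_z^{-1}b(z)$ and, with $d_u=\gamma_u\tp\gamma_u$,
$$\e'(z)=1+\sum_u\theta_ur_ud_u(z),\quad\text{evaluated at }{\bf r}=U(z).$$
When $U(z)$ has positive coordinates, this is $\psi\tp\psi$ at $(z,U(z))$.

For fixed $z$, almost surely $\e'(z)\ne0$. Indeed $\e'(z)$ is an affine function of $r_3$ with slope $d_3-\ell(g_3)$, where $\ell$ is the real linear map sending $g_1,g_2$ to $d_1,d_2$. This slope is almost surely nonzero by Lemma \ref{nondeg}, and $r_3$ has a density given the rest of $\Fa$.

Condition on $\Fa$. By Lusin's theorem, almost all of $D$ is covered by disjoint compact sets $K$ of regular points with the following properties. On $K$ the map $L_z$ is invertible, and the vectors $\gamma_1(z)$, $\gamma_2(z)$ and $\sum_{u\ne1,2}Z(o,u)\gamma_u(z)$ are continuous in $\ell^2$. The identity preceding \eqref{diff} shows that $b,g_1,g_2$ are Lipschitz on $K$, and hence so is $U$. For $z'\to z$ in $K$, it also gives
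$$L_{z'}\big(U(z')-U(z)\big)=\e(z',U(z))=(z'-z)\big(\e'(z)+o(1)\big).$$
So the Jacobian of $U$ at a density point of $K$ is $|\e'(z)|^2/|\det L_z|$. A density point with $U(z)={\bf r}$ and $\e'(z)\neq0$ belongs to $\Lambda_o$. The area formula for Lipschitz maps \cite[3.2.5]{federer} now yields
$$\E[\nu(1)\,|\,\Fa]\ge\int_Dh(z)\,dz,\qquad h(z)=\frac{f(U(z))\,\|\psi(z,U(z))\|^2}{|\det L_z|}.$$

{\it Step 4: $\E h(z)=H(z,0)$.} Both sides are values at $0$ of densities of the same measure, and we must check that the two versions agree there. Split $\Sigma=\Sigma_1+\Sigma_2$ and $\|\psi\|^2=W_1+W_2$ according to the color of the edge at the root, putting the term $1$ in $W_1$. The two pairs $(\Sigma_c,W_c)$ are independent. Since $g$ has a density, each $\Sigma_c$ has a bounded continuous density $p_c$. Integrating first over the edges of color $1$ at the root and their subtrees, we get
$$\E h(z)=\E\big[\tilde h_1(z-\Sigma_2)+W_2\,\tilde p_1(z-\Sigma_2)\big],$$
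where $\tilde p_1$ and $\tilde h_1$ are some densities of $\P(\Sigma_1\in dx)$ and $\E[W_1;\Sigma_1\in dx]$. As $\Sigma_2$ has a density, any versions may be used. We take $p_1$ and
$$h_1(x)=p_1(x)+\E\Big[\|\gamma\|^2\int_0^\infty p_1(x-rg)\,\beta r^{-\beta}dr\Big].$$
Now $\E p_1(x-\Sigma_2)=p(x)$ for every $x$, both sides being continuous. Applying Mecke's formula to $W_2$, we recover \eqref{H} at $y=0$. This proves \eqref{lower}.
\end{proof}

\section{A measure with atoms of rank one}\label{secrank}

Rooting the tree at another vertex $x$ gives objects $\psi^x(z)$, $\e^x(z)$, $\Lambda_x$ and $a_x$. The countable set $\Lambda=\Lambda(T)=\bigcup_x\Lambda_x$ is equivariant. It is almost surely nonempty, by Proposition \ref{kacrice} and ergodicity.

\begin{prop}\label{povm}
There is an equivariant family $(v_\l)_{\l\in\Lambda}$ of nonzero vectors of $\ell^2(T)$, each defined up to a phase, such that $\sum_\l\pr{v_\l}\le1$ and
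$$\Theta(\varphi):=\sum_{\l\in\Lambda}\varphi(\l)\pr{v_\l}\in\Na$$
for every bounded Borel function $\varphi$ on $D$.
\end{prop}

We will remove the large columns of $(z-Z)^{-1}$, an operation that uses $\Da$. The next lemma shows that the result stays close to $\Na$.

\begin{lem}\label{clip}
Let $G$ be affiliated with $\Na$ and let $\pi\in\Ma$ be a projection. If $G\pi=Y+Y'$ with $\|Y\|\le B$ and $Y'\in L^2(\Ma)$, then
$$\|G\pi-E_\Na(G\pi)\|_2^2\le C\|Y'\|_2^2+CB^2\tau(1-\pi),$$
where $C$ is a universal constant.
\end{lem}

\begin{proof}
Let $q=1_{|G|>2B}$ and $G'=G(1-q)\in\Na$. On the range of $q\wedge\pi$ we have $\|Y'\xi\|\ge B\|\xi\|$. Hence
$$\tau(q)\le\tau(q\wedge\pi)+\tau(1-\pi)\le B^{-2}\|Y'\|_2^2+\tau(1-\pi).$$
On the range of $(1-q)\wedge\pi$ we have $G'-Y=Y'$, and everywhere $\|G'-Y\|\le3B$. So $\|G'-Y\|_2^2\le\|Y'\|_2^2+9B^2(\tau(q)+\tau(1-\pi))$. It remains to bound the distance from $G\pi$ to $L^2(\Na)$ by $\|Y-G'\|_2+\|Y'\|_2$.
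\end{proof}

\begin{proof}[Proof of Proposition \ref{povm}]
For $z\in D$, the operator $G(z)=(z-Z)^{-1}$ is affiliated with $\Na$, and $G(z)e_x=\psi^x(z)/\e^x(z)$. Let $\pi_t(z)\in\Da$ be the projection on the vertices with $|\e^x(z)|>1/t$, and put $G_t=G\pi_t$. Since $p$ is bounded, $\tau(1-\pi_t)\le Ct^{-2}$.

Define $Y$ from $G_t$ by modifying each $\psi^x(y)$ as follows. Replace it by $0$ if $(x,y)\notin\Gamma_L$, and otherwise by the nearest complex number of modulus at most $L$. Schur's test gives $\|Y\|\le L^2t$. By Proposition \ref{kacrice}, $(\log t)^{-1}\int_D\|G_t-Y\|_2^2\,dz$ has a limit as $t\to\infty$. By dominated convergence this limit vanishes as $L\to\infty$. Lemma \ref{clip} therefore gives
$$\int_D\|G_t-E_\Na G_t\|_2^2\,dz=o(\log t),\qquad\text{while}\qquad\int_D\|G_t\|_2^2\,dz=O(\log t).$$

Let $\phi_\l$ be a unit eigenvector of $Z$ for $\l\in\Lambda$. For $m\in\Ma$ and $\varphi$ bounded and continuous, Proposition \ref{kacrice} shows that
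$$\frac1{2\pi\log t}\int_D\varphi(z)\,\tau(G_t^*mG_t)\,dz\longrightarrow\omega_\varphi(m):=\E\sum_{\l\in\Lambda_o}\varphi(\l)a_o(\l)\langle\phi_\l,m\phi_\l\rangle .$$
On the left, $G_t$ can be replaced by $E_\Na G_t$ without changing the limit. Hence $\omega_\varphi(m)=0$ whenever $E_\Na m=0$. This extends to all bounded Borel $\varphi$. The functional $\omega_\varphi$ is normal, so $\omega_\varphi=\tau(K(\varphi)\,\cdot\,)$ with $K(\varphi)\in L^1(\Na)$, and $K(\varphi)\ge0$ when $\varphi\ge0$.

Let $n=(1+K(1))^{-1/2}\in\Na$, an injective operator. For $0\le\varphi\le1$, the element $nK(\varphi)n$ lies in $\Na$, between $0$ and $1$. Test it against bounded kernels supported on $\Gamma_L$ and use mass transport. This shows that its kernel is that of $\sum_\l\varphi(\l)\pr{v_\l}$, where
$$v_\l=\Big(\sum_{x:\,\l\in\Lambda_x}a_x(\l)\Big)^{1/2}n\phi_\l .$$
Taking diagonal test kernels also shows that the sums over $x$ are finite.
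\end{proof}

The rest of the argument uses Sections \ref{secgreen}--\ref{secrank} only through Proposition \ref{povm} and the fact that $\Lambda\neq\emptyset$.

\section{Rigidity of the tree}\label{secrigid}

For a set $C$ of vertices, $P_C$ is the projection on $\ell^2(C)$. A {\it random equivariant operator} is a random contraction of $\ell^2(T)$ whose conditional law given $(T,o)$ does not depend on $o$. The next lemma is an elementary instance of the control of commutants in amalgamated free products \cite{IPP}.

\begin{lem}\label{commutant}
A random equivariant operator $m$ which commutes with $X_c$ almost surely commutes with $P_C$ for every $c$-cluster $C$. If it commutes with $X_1$ and $X_2$, it is almost surely a scalar.
\end{lem}

\begin{proof}
Let $x,y$ lie in distinct $c$-clusters $C,C'$. Let $x$ send the mass $\E[|m(x,y)|^2\,|\,T]$ to the vertex of $C$ nearest to $C'$. Each vertex sends at most $1$ in total, so each vertex almost surely receives a finite mass. Therefore $V=P_CmP_{C'}$ is Hilbert--Schmidt.

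The operator $V$ intertwines the restrictions of $X_c$ to $C'$ and to $C$. Suppose $V\ne0$. An eigenspace of $V^*V$ for a positive eigenvalue is finite dimensional and invariant under $R^c$, so it contains an eigenvector of $X_c$. Its image under $V$ is an eigenvector in $\ell^2(C)$ for the same eigenvalue. But the $c$-clusters, rooted at their vertices nearest to $o$, are countably many independent trees with one color. By Lemma \ref{noatom} no two of them share an eigenvalue. So $V=0$.

A $1$-cluster and a $2$-cluster meet in at most one vertex. So if $m$ commutes with both operators it is diagonal, and then it is constant along edges.
\end{proof}

Let $\Ba$ be the countable set of $*$-polynomials in $R^1,R^2$ with coefficients in $\mathbb Q[i]$. By Kaplansky's theorem, for each dyadic square $Q$ there is a bounded sequence in $\Ba$ converging to $\Theta(1_Q)$ in $\|\cdot\|_2$. After extraction,
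\begin{equation}\label{kap}
\text{a deterministic sequence of }\Ba\text{ converges strongly to }\Theta(1_Q)\text{ on almost every }\ell^2(T).
\end{equation}

\begin{lem}\label{irred}
Almost surely, $\Ba$ acts irreducibly on $\ell^2(T)$.
\end{lem}

\begin{proof}
By \eqref{kap}, the von Neumann algebra generated by $\Ba$ on $\ell^2(T)$ contains each $\Theta(1_Q)$. Shrinking $Q$, it contains each $\pr{v_\l}$. Hence the closed spaces $H_\l=\overline{\Ba v_\l}$ are irreducible, and any two of them are equal or orthogonal. Give the distinct ones independent uniform labels $\xi_H\in[0,1]$, and let $m$ act as $\xi_H$ on $H$ and as $0$ on the orthogonal complement of their sum. By Lemma \ref{commutant}, $m$ is a scalar. Since $\Lambda\ne\emptyset$, there is exactly one space $H$, and it is $\ell^2(T)$.
\end{proof}

The last lemma of this section is deterministic. In it, $T$ and $T'$ are weighted trees with two colors, in which each vertex has edges of both colors, and whose adjacency operators are self-adjoint as in Section \ref{sectree}.

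\begin{lem}\label{hear}
Identify $\ell^2(T)$ with $\ell^2(T')$ through a unitary which intertwines $X_c$ and $X'_c$ for $c=1,2$. Assume that, for each $c$, the projections on the $c$-clusters of $T$ commute with those on the $c$-clusters of $T'$. Then the two vertex bases agree up to phases, and $T$ is isomorphic to $T'$.
\end{lem}

\begin{proof}
Write $C_c(x)$ and $C'_c(x')$ for the clusters of $x\in T$ and $x'\in T'$.

We first show that each $e_x$ is supported on a single cluster of $T'$, of one color or the other. Let $P$ and $\tilde P$ be the projections on a $1$-cluster and on a $2$-cluster of $T'$. They commute with each other. Also $P$ preserves the $1$-clusters of $T$, and $\tilde P$ preserves the $2$-clusters of $T$. Take $u\in C_1(x)$ and $v\in C_2(x)$, both different from $x$. Then $C_1(u)\cap C_2(v)=\{x\}$ and $C_2(u)\cap C_1(v)=\emptyset$, so
$$P(u,x)\tilde P(x,v)=(P\tilde P)(u,v)=(\tilde PP)(u,v)=0 .$$
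Hence $e_x$ is an eigenvector of all the $P$ or of all the $\tilde P$, which is the claim.

Assume now that some $e_x$ is not a multiple of a vertex vector of $T'$. By symmetry between the colors we may suppose that it is supported on a $2$-cluster $J$ of $T'$. Take $x'_1\ne x'_2$ in its support, and put $\phi_j=e_{x_j'}$ and $C=C_1(x)$. The vector $\phi_j$ is proportional to $P_{C_1'(x_j')}e_x$, so $\phi_j\in\ell^2(C)$. The vectors $\phi_1,\phi_2$ are orthogonal and both nonzero at $x$. So both are nonzero at some other vertex $u\in C$. Since $e_u$ is proportional to $P_{C_2(u)}\phi_1$, we have $e_u\in\ell^2(J)$.

Let $B_j$ be the component of $x'_j$ in $T'$ after removal of the edges of color $2$ at $x'_j$. The sets $B_1,B_2$ are disjoint, $B_j\cap J=\{x'_j\}$, and $\ell^2(B_j)$ reduces $X_1$. The vector $X_1\phi_j$ is nonzero and supported on $C'_1(x_j')\setminus\{x'_j\}$. Choose $y_j\in T$ with $\kappa_j=\langle\phi_j,X_1e_{y_j}\rangle\ne0$. A cluster of $T'$ which supports $e_{y_j}$ meets $C'_1(x_j')\setminus\{x'_j\}$, so it is contained in $B_j$. Therefore $y_1\ne y_2$ and
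$$P_JX_1e_{y_j}=\kappa_j\phi_j .$$
Take the scalar product with $e_x$ and with $e_u$, which lie in $\ell^2(J)$. We see that $y_1$ and $y_2$ are both adjacent to $x$ and to $u$. This is a cycle in $T$, a contradiction.

So the bases agree up to phases. As the weights are positive, the resulting bijection preserves edges, colors and weights.
\end{proof}

\section{Proofs of the first part of Theorem \ref{main3} and of Theorem \ref{main2}}\label{secproof}

Let $\Ea$ be the set of pairs $(T,\l)$, where $T$ is unrooted and $\l\in\Lambda(T)$. Let $x(\l)$ be the vertex where $|v_\l|$ is largest, ties being broken by a Borel order on rooted trees. Rooting at $x(\l)$ makes $\Ea$ a standard Borel space. It carries the measure
$$\Q(f)=\E\sum_{\l:\,x(\l)=o}f(T,\l).$$
For bounded $f$ on $\Ea$, put $\Theta(f)=\sum_\l f(T,\l)\pr{v_\l}\in\Ma$. Mass transport gives
\begin{equation}\label{palm}
\tau(m\Theta(f))=\int f\,\langle v_\l,mv_\l\rangle\,d\Q,\qquad m\in\Ma .
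\end{equation}
It also shows that a Borel partial bijection of $\Ea$ which changes only $\l$ preserves $\Q$, and that a property of $T$ holds $\Q$-almost everywhere if and only if it holds almost surely. Define
$$s(T,\l)=\big(\l,(\langle v_\l,bv_\l\rangle)_{b\in\Ba}\big).$$

\begin{lem}\label{inj}
The map $s$ is injective outside a $\Q$-null set.
\end{lem}

\begin{proof}
We discard the trees for which \eqref{kap} or Lemma \ref{irred} fails. The positive function $\|v_\l\|^2$ is integrable and is a coordinate of $s$. So $\Q$ disintegrates into probability measures $\Q_s$ on the fibers of $s$.

Suppose that $s(T,\l)=s(T',\l)$. By irreducibility, $bv_\l\mapsto bv'_\l$ extends to a unitary $U:\ell^2(T)\to\ell^2(T')$ which intertwines $X_c$ and $X'_c$. Such a unitary is unique up to a phase, by Schur's lemma. By \eqref{kap} it intertwines all the $\Theta(1_Q)$. Hence
\begin{equation}\label{all}
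\Lambda(T)=\Lambda(T'),\qquad U\pr{v_\mu}U^*=\pr{v'_\mu},\qquad s(T,\mu)=s(T',\mu)\quad\text{for all }\mu\in\Lambda(T).
\end{equation}

We claim that, for almost every $T$, the law of $T'$ under $\Q_{s(T,\l)}$ does not depend on $\l\in\Lambda(T)$. For $b\in\Ba$ and dyadic squares $Q,Q'$, define a partial bijection $\iota$ of $\Ea$ as follows. We set $\iota(T,\l)=(T,\mu)$ if $\l\in Q$, $\mu\in Q'$, and $|\langle v_\mu,bv_\l\rangle|$ is positive and decreases strictly when $\l$ is replaced by any other point of $\Lambda\cap Q$, or $\mu$ by any other point of $\Lambda\cap Q'$.

These countably many maps connect all pairs $\l,\mu$. Indeed, irreducibility provides $b$ with $\langle v_\mu,bv_\l\rangle\ne0$. The bound $\Theta(1)\le1$ then leaves only finitely many competitors, which small squares exclude. By \eqref{all}, $\iota$ maps entire fibers of $s$ onto entire fibers. It preserves $\Q$, so by uniqueness of the disintegration it carries $\Q_{s(T,\l)}$ to $\Q_{s(T,\mu)}$ almost everywhere. This proves the claim.

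Given $T$, sample $T'$ from this law, and give the $c$-clusters $C'$ of $T'$ independent uniform labels $\xi_{C'}$. By the claim, $\sum_{C'}\xi_{C'}U^*P_{C'}U$ is a random equivariant operator. It commutes with $X_c$. By Lemma \ref{commutant}, its eigenprojections $U^*P_{C'}U$ commute with the projections on the $c$-clusters of $T$. Lemma \ref{hear} gives $T'=T$ almost surely. So almost every $\Q_s$ is a Dirac mass.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{main3}]
Let first $k=2$. Let $\mathcal S$ be the space of bounded Borel functions $f$ on $\Ea$ such that $\Theta(\varphi f)\in\Na$ for all bounded Borel $\varphi=\varphi(\l)$. By Proposition \ref{povm} it contains $1$. It is closed under bounded pointwise limits and under multiplication by functions of $\l$.

Take $f\in\mathcal S$ and $b\in\Ba$. Let $V:\ell^2(\Lambda)\to\ell^2(T)$ be the contraction sending $e_\l$ to $v_\l$. Summing over the dyadic squares of side $2^{-j}$,
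$$\sum_Q\Theta(1_Q\varphi f)\,b\,\Theta(1_Q)=V\varphi f\Big(\sum_Q1_QV^*bV1_Q\Big)V^* .$$
As $j\to\infty$, the bracket converges boundedly and strongly to the diagonal part of $V^*bV$. So $f\langle v_\l,bv_\l\rangle\in\mathcal S$. By the monotone class theorem $\mathcal S$ contains all bounded Borel functions of $s$. By Lemma \ref{inj} it contains all bounded Borel functions on $\Ea$.

Let now $m\in\Ma$ satisfy $E_\Na m=0$. For $b,b'\in\Ba$ and all $f$ we have $\tau(b'mb\,\Theta(f))=0$. By \eqref{palm}, $\langle v_\l,b'mb\,v_\l\rangle=0$ almost everywhere. Since $\Ba v_\l$ is dense, $m=0$. Thus $\Na=\Ma$.

For $k>2$, apply this to the components of the edges of colors $1$ and $c$, which are trees with two colors. We find that $\Na$ contains all diagonal operators given by bounded functions of the weights of one color at a vertex. It also contains, for all $c,j,l$, the partial isometry which moves along the edges of color $c$ that are $j$-th heaviest of that color at one end and $l$-th heaviest at the other. Conjugating the former by products of the latter generates $\Da$. Together with these partial isometries, $\Da$ generates $\Ma$.
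\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The limit $W(R)$ or $\chi[X_c]$ belongs to $L^2(\Ma)=L^2(\Na)$, where the $*$-polynomials in $R$ are dense. Choose $P$ at squared distance at most $\delta$ from it, and apply Proposition \ref{conv}.
\end{proof}

\section{Study of the limiting algebra. Proof of Theorem \ref{main}}\label{secoe}

By Fourier transform, $L(\Z\wr\F_\infty)$ is the crossed product of the Bernoulli shift of $\F_\infty$ with a nonatomic base, and $L(\bigoplus\Z)$ is its Cartan subalgebra. By \cite{FM}, the second part of Theorem \ref{main3} follows from the next statement.

\begin{prop}\label{oe}
$\Ra$ is isomorphic to the orbit relation of this Bernoulli shift.
\end{prop}

We write both relations in a common form. Let $(Y,\pi)$ be a standard probability space with an ergodic, hyperfinite, measure preserving relation with infinite classes. Let $I$ be a countable set of {\it types}, with an involution $i\mapsto\bar\imath$ without fixed points. Let $(Y_i)_{i\in I}$ be disjoint Borel subsets of $Y\times\N$, whose points we call {\it ports}. We assume that $Y_i$ and $Y_{\bar\imath}$ have the same measure $m_i\in]0,\infty[$. A {\it piece} is an equivalence class of $Y$ together with its ports.

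Start from a root sampled from $\pi$, and from its piece. Join each port of type $i$ to a port sampled independently from the normalized measure on $Y_{\bar\imath}$, which comes with a new piece. Repeat with the unused ports of the new pieces. Changing the root in the resulting tree of pieces defines a measured relation, which we call a {\it glued relation}.

\begin{lem}\label{glue}
Up to isomorphism, a glued relation depends only on $I$, its involution, and the masses $m_i$. Suppose that the pairs $\{i,\bar\imath\}$ can be grouped into infinitely many blocks of mass $1$, each pair counting for $m_i$. Then the glued relation is isomorphic to that of the Bernoulli shift.
\end{lem}

\begin{proof}
Take two systems with the same masses. By Dye's theorem \cite{dye} we may assume that they have the same hyperfinite relation. By ergodicity there are measure preserving bijections $Y_i\to Y'_i$ which move each port inside its piece. Slide the ends of all joining edges by these bijections. This operation is invertible, does not change the vertices, and does not use the root. It maps the law of the first tree of pieces to that of the second.

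For the second claim, let $I_n$ consist of one representative of each pair in the $n$-th block. Write $\F_\infty=\langle a,s_1,s_2,\dots\rangle$. Give each $h\in\F_\infty$ a uniform label, and give the edge $(h,hs_n)$ the label $i\in I_n$ with probability $m_i$, all independently. This is a Bernoulli shift with a nonatomic base. Take as pieces the cosets of $\langle a\rangle$, with the labels of their vertices and of all incident edges. An outgoing edge with label $i$ is a port of type $i$, and an incoming one is a port of type $\bar\imath$. Then $Y$ is a Bernoulli shift of $\Z$, and the labeled Cayley graph is exactly the tree of pieces with masses $m_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{oe}]
{\it Relabeling.} The color and the weight of an edge form a point of a standard, nonatomic, $\sigma$-finite space of infinite mass. We identify this space with $\N\times[0,1]$. Each edge then has a {\it class} $j\ge1$ and a uniform label, and each vertex has a Poisson$(1)$ number of children of each class. In particular $\Ra$ does not depend on $\alpha$ or $k$.

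Split each label into a fair bit and three uniform variables $U_0,U_1,U_2$. Orient each edge by comparing, for a Borel order, the $U_0$-labeled trees rooted at its two ends, and reverse it if the bit is $1$. Attach $(U_0,U_1)$, recoded as one uniform variable, to the tail, and attach $U_2$ to the head. This map is invertible and equivariant. It produces independent fair orientations, and independent uniform labels on the half-edges.

{\it Two perfect matchings.} We build one matching from the odd classes and one from the even classes, examining the classes in increasing order. Let $e$ be an edge of class $j$ at $x$. Call the half-edge $(x,e)$ {\it free} if $e$ is the only edge of class $j$ at $x$, and $x$ is not matched by an edge of smaller class of the same parity. The edge $e$ enters the matching when both of its halves are free. Whether $(x,e)$ is free depends only on $j$ and on the component of $x$ in $T\setminus\{e\}$.

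The probability $u_j$ that the root is still unmatched, in the relevant parity, when class $j$ is examined satisfies $u_{j+2}=u_j-e^{-2}u_j^2$. So it tends to $0$, and both matchings are perfect. Their union is a spanning forest of two-sided infinite lines. These lines will be the pieces.

{\it The types.} The type of a half-edge records its class, its direction, and which of the two halves of its edge are free. The type $\bar\imath$ is that of the opposite half. Let $Y$ be the space of rooted lines, decorated with the labels and types of all half-edges at their vertices. The ports are the half-edges outside the matchings, numbered at each vertex by class and label. Types of mass zero are discarded.

We have $m_i=m_{\bar\imath}<\infty$ by mass transport, and $\sum m_i=\infty$. A pair of types can be split in any proportions, by also recording an interval containing the label of the tail. Enumerate the pairs and cut them where the partial sums of the masses cross an integer. This groups them into blocks of mass $1$.

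The relation on $Y$ is generated by an action of the infinite dihedral group, so it is hyperfinite. To each edge of a line attach the decorations of its own parity at its two ends. These data depend only on the component, containing that edge, of the edges of that parity. The successive edges of a line lie in distinct components, which are independent. Hence the shift by two steps along the line is a Bernoulli shift, and the relation on $Y$ is ergodic.

{\it The gluing.} Given the class and direction of an edge, its two sides are independent. Prescribing its type imposes one condition on each side separately. The decorations of one side depend on the other side only through that type. By induction over the generations, the decorated tree is therefore a multitype branching process: given the decorations of an explored subtree, the remaining branches are independent, with laws depending only on the types of the half-edges leading to them. By mass transport, the branch beyond a half-edge of type $i$ has the law of the side which contains a typical half-edge of type $\bar\imath$. Exploring one line at a time, we recognize the tree of pieces. So $\Ra$ is a glued relation, and Lemma \ref{glue} applies.
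\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first item is contained in Proposition \ref{conv}, and the second follows from Theorem \ref{main3}. The third follows from three known results. The crossed product of a free ergodic probability measure preserving action of $\F_\infty$ has a unique Cartan subalgebra up to unitary conjugacy \cite{PV}. In a free group factor, the normalizer of a diffuse amenable subalgebra generates an amenable algebra \cite{OP}, whereas the normalizer of $\Da$ generates the nonamenable factor $\Na$. Finally, $\delta_0\le1$ for every finite generating family of a factor with a Cartan subalgebra \cite{voi96}.
\end{proof}

\section{Appendix: Densities of complex stable laws}

Let $g$ be a complex random variable with $\sigma^\beta:=\E|g|^\beta\in]0,\infty[$. Let $\Sigma=\sum_u\theta_ur_ug_u$ be as in Section \ref{secgreen}, with $g_u$ independent copies of $g$. We need bounds which are uniform in the law of $g$. They are the reason for the phase $e^{i\pi/4}$ in the definition of $Z$.

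\begin{lem}\label{stable}
$\Sigma$ has a continuous density $p$. With $C$ depending only on $\beta$, the integral of $p$ along any line is at most $C/\sigma$, and
$$p(x)\le C\sigma^{-2}(1+|x|/\sigma)^{-1-\beta},\qquad \P(|\Sigma|>s)\le C(\sigma/s)^\beta .$$
\end{lem}

\begin{proof}
By scaling we may take $\sigma=1$. The sum $\sum_ur_u|g_u|$ then has a fixed positive $\beta$-stable law, which gives the tail bound. Since $|\cos|^\beta+|\sin|^\beta\ge1$,
$$|\E e^{i\Re(\bar\xi\Sigma)}|=\exp\big(-c_\beta\E[|\Re\bar\xi g|^\beta+|\Im\bar\xi g|^\beta]\big)\le e^{-c_\beta|\xi|^\beta}.$$
So $p$ is continuous and bounded by $C$, and so are the densities of its one dimensional projections. This bounds the integral of $p$ along almost every line of a given direction, and along every line by Fatou's lemma.

In polar coordinates, the L\'evy measure of $\Sigma$ is $\beta r^{-1-\beta}dr\,\varpi(d\omega)$, where $\varpi$ has mass $2$. Apply Mecke's formula to $\E[\Sigma f(\Sigma)]$ for compactly supported $f$. We get, for almost every $x$,
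$$xp(x)=\int\varpi(d\omega)\int_0^\infty\omega\,p(x-r\omega)\,\beta r^{-\beta}dr .$$
Cut the integral at $r=|x|/2$, and use the bound along lines for the larger values of $r$. The function $S(a)=\sup_{|x|\ge a}p(x)$ then satisfies
$$S(a)\le Ca^{-1-\beta}+Ca^{-\beta}S(a/2).$$
Starting from $S\le C$, finitely many iterations give $S(a)\le Ca^{-1-\beta}$ for $a\ge1$.
\end{proof}

\end{document}
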